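# Minkowskian open/closed conformal field theory beyond the Cardy case: existence and Morita classification of boundary conditions

Claude

*Autonomous unpublished manuscript*

**Abstract.** Working in algebraic quantum field theory, we prove that every complete two-dimensional conformal field theory with equal left and right central charges has a conformal boundary condition satisfying the boundary-boundary and bulk-boundary Haag dualities. We assume neither rationality, nor discrete spectrum, nor a vacuum. The boundary condition can be chosen split exactly when the closed-string state space factorizes over three arcs. Split boundary nets are Morita equivalent if and only if their bulk theories are isomorphic, as Gui proposed. Without the split property this statement is false, and for factorizable theories we show that the missing invariant is a factor.

## 1 Introduction

### 1.1 Boundary conditions beyond rational CFT

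A conformal boundary condition of a two-dimensional conformal field theory (CFT) reflects the left-moving stress tensor into the right-moving one. It can therefore exist only if the two central charges $c_+$ and $c_-$ agree; see [HOW21] for a discussion. It is commonly expected that a modular invariant CFT has no other obstruction.

This is known when the same rational chiral algebra acts on both sides. It was proved categorically in [KR09], and for conformal nets in [CKL13, BKL15], building on [LR04]. In that setting, two algebras of boundary fields are Morita equivalent exactly when they have the same bulk theory [KR08, BKL15]. These proofs use Frobenius algebras or Q-systems of finite index. The related construction of phase boundaries in [BKLR16] was extended in [DVG18] to infinite direct sums of finite-index sectors. None of these methods applies if the two sides are only known to share a Virasoro algebra with $c>1$. They do not even cover the product of an arbitrary holomorphic theory with an antiholomorphic one of the same central charge.

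Beyond the rational case, boundary conditions have been constructed in particular models, notably Liouville CFT; see [GRW26]. Gui [Gui26] formulated open/closed CFT on Minkowski spacetimes without assuming a vacuum, and constructed the Cardy-type theory of every conformal net. There the closed CFT is built from a boundary condition that is given at the outset. In [Gui26, Sec. 1.5] he asks for a theory that is not limited to the Cardy type, and proposes that the Morita theorem should hold in general.

**Question 1.1.** Does an arbitrary modular invariant CFT with $c_+=c_-$ extend to an open/closed CFT? If so, to what extent does the closed theory determine the open one?

### 1.2 Open CFTs of a given closed CFT

We use the setting of [Gui26, Sec. 1.2]. A **bulk CFT** over a conformal net $\mathcal A$ is a net $\mathcal B$ on the Einstein cylinder containing a left-moving and a right-moving copy of $\mathcal A$. We call it **complete** if its local algebras are factors and it satisfies the split property and Haag duality for one and for two double cones. The last condition is the Minkowskian form of modular invariance.

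An **open CFT** of $\mathcal B$ consists of an action of $\mathcal B$ on the strip $(0,\pi)\times\mathbb R$, in which the two copies of $\mathcal A$ join into a single $\mathcal A$-module, together with a left and a right boundary net. We require the boundary-boundary and the bulk-boundary Haag dualities. If $\mathcal A$ is the Virasoro net $\mathrm{Vir}_c$, we speak of a conformal boundary condition. Precise definitions are in Ch. 2.

### 1.3 Main results

**Main Result 1.2.** Let $\mathcal A$ be any conformal net, and let $\mathcal B$ be any complete bulk CFT over $\mathcal A$.

1. $\mathcal B$ has an open CFT. In particular, every complete CFT with $c_+=c_-$ has a conformal boundary condition. See Thm. 3.4.
2. If $\mathcal B$ has a vacuum, the open CFT can be chosen with a unique vacuum and a PCT operator exchanging its two boundary nets. See Thm. 3.5.
3. Any two complete CFTs with the same central charges $(c_+,c_-)$ are joined by a topological interface. See Cor. 3.6.

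Call $\mathcal B$ **factorizable** if its Hilbert space is a tensor product of three spaces, localized in three slightly overlapping arcs of the spatial circle (Def. 4.3). The analogous condition for two arcs is the split property.

**Main Result 1.3.** All bulk CFTs below are complete.

1. $\mathcal B$ has an open CFT with split boundary nets if and only if $\mathcal B$ is factorizable. See Thm. 4.11.
2. Two split open CFTs are Morita equivalent if and only if their bulk CFTs are isomorphic. See Cor. 4.9.
3. If $\mathcal B$ is factorizable, each open CFT of $\mathcal B$ determines a factor $P$, which is a complete invariant of Morita equivalence over $\mathcal B$. The open CFT is split exactly when $P$ is of type I. See Thm. 4.8.
4. Statement 2 is false without the split property, even for a rational bulk CFT and open CFTs with a unique vacuum. See Thm. 4.12.

The relation between boundary conditions and tensor factorizations has been discussed in the physics literature [OT15, HOW21]. Statement 1 shows that a purely kinematical factorization suffices to produce a split boundary condition preserving any chiral symmetry common to the two sides.

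### 1.4 Proof strategies

We first fuse the closed-string state space with the vacuum module of $\mathcal A$ along a double cone of the strip. The result does not depend on the double cone, because the strip is simply connected, and it carries an action of $\mathcal B$. This construction is a Q-system-free counterpart of those in [CKL13, BKLR16], and it uses a version of the L operators of [Gui21].

We then decompose the resulting representation into irreducibles. As in the appendix of [KLM01], the split property keeps almost all components locally normal. The key observation is that in any irreducible component, Haag duality for two double cones forces the Haag dualities of the strip. The proof uses one type I factor and no index theory.

For Main Result 1.3, a factorization of $\mathcal B$ lets us cut any strip into a left and a right half, described by a factor $P$ and its commutant. Halves of different strips can be glued, in the spirit of the fusion of defects in [BDH19]. The counterexample comes from an irrational gluing of free bosons. Its non-discrete set of charges destroys the split property, much as in an example of [MTW18].

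### 1.5 Future directions

Our boundary conditions are boundary conditions in the sense of algebraic quantum field theory. We do not prove that they have finite boundary entropy. For general $\mathcal A$ this is impossible (Rem. 4.13), and for $\mathcal A=\mathrm{Vir}_c$ it remains open. When $\mathcal B$ has no vacuum, we do not construct a PCT operator. We also leave open the following problem.

**Problem 1.4.** Is every complete bulk CFT with $c_+=c_-$ factorizable?

### 1.6 Outline

Chapter 2 contains the definitions. Chapter 3 proves Main Result 1.2, and Chapter 4 proves Main Result 1.3.

## 2 Preliminaries on chiral, bulk and boundary nets

Hilbert spaces are separable and nonzero, and $\mathfrak L(\mathcal H)$ denotes the bounded operators on $\mathcal H$. Representations of von Neumann algebras are normal and unital, so representations of factors are faithful. Tensor products are spatial. We use two facts about them.

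**(T1)** Let $F$ be a type I factor. If $F\subset X$, then $X=F\vee(F'\cap X)$. If $Y$ commutes with $F$, then $F\vee Y\simeq F\otimes Y$ and $(F\vee Y)\cap F'=Y$, and any two commuting representations of $F$ and $Y$ extend to $F\vee Y$.

**(T2)** If $P$ is a factor and $P\otimes1\subset X\subset P\otimes Y$, then $X=P\otimes S$ for a von Neumann subalgebra $S\subset Y$ [GK96].

### 2.1 Conformal nets

An **interval** is a nonempty open interval of $\mathbb R$ of length $<2\pi$. For $K=(a,b)$ put $K'=(b-2\pi,a)$. Let $\mathscr G$ be the group of diffeomorphisms of $\mathbb R$ commuting with translation by $2\pi$, and let $\mathscr G_c$ be its central extension with central charge $c$. Let $\mathscr G_c(K)$ be the subgroup fixing $K'$ pointwise. The group $\mathscr G_c$ is connected and is generated by these subgroups [Hen19]. It contains the universal cover Möb of the Möbius group.

Conformal nets $(\mathcal A,\mathcal H_0,U_0)$ are as in [Gui26, Sec. 2.1]. We write $\mathcal A(K)$ for the algebra of the image of $K$ in $\mathbb R/2\pi\mathbb Z$. These algebras are type III factors, and $\mathcal A$ satisfies additivity and Haag duality. It is also **split** [MTW18]: whenever $K_1\Subset K_2$, there is a type I factor between $\mathcal A(K_1)$ and $\mathcal A(K_2)$.

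An **$\mathcal A$-module** $(\mathcal K,\pi)$ is a family of representations $\pi_K$ of the $\mathcal A(K)$ on $\mathcal K$, compatible with inclusions and satisfying $\pi_{K+2\pi}=\pi_K$. It carries a unique continuous unitary representation $U$ of $\mathscr G_c$ with $U(g)=\pi_K(U_0(g))$ for $g\in\mathscr G_c(K)$, and $\pi$ is covariant under $U$; see [Hen19] and [Gui26, Sec. 2.2]. The generator $L_0$ of rotations is positive [Wei06].

A **vacuum** of a module is a unit vector fixed by Möb. We use the standard facts that a vacuum generates a copy of the module $\mathcal H_0$, and that a vector fixed by a parabolic one-parameter subgroup of Möb is fixed by Möb; cf. [GL96].

### 2.2 Double cones in the strip

In the coordinates $u^\pm=t\pm x$, the Einstein cylinder is $\mathbb R^2/(2\pi,-2\pi)\mathbb Z$. A **double cone** is the image of a product $I\times J$ of intervals. The open strip $0<x<\pi$ is the convex set $0<u^+-u^-<2\pi$, which embeds in the cylinder.

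Let $\mathcal O_{\rm op}$ be the set of double cones with closure in the open strip. These are the sets
$$O=I\times J=(i_0,i_1)\times(j_0,j_1),\qquad j_0<j_1<i_0<i_1<j_0+2\pi .$$
To such an $O$ we attach the intervals
$$E_+=(j_1,i_0),\qquad E_-=(i_1-2\pi,j_0),\qquad \widehat E=(j_0,i_1).$$
The intervals $E_+$ and $E_-$ parametrize the parts of the two boundary lines that are spacelike to $O$, and $\widehat E'=E_-$. The group $\mathscr G$ acts transitively on $\mathcal O_{\rm op}$ by $gO=gI\times gJ$.

For $0<a<b<\pi$, let $O[a,b]=(a,b)\times(-b,-a)$. This is the double cone over the segment $a<x<b$ at time $0$.

### 2.3 Bulk CFTs

**Definition 2.1.** A **bulk CFT over $(\mathcal A_+,\mathcal A_-)$** consists of a Hilbert space $\mathcal H_{\rm cl}$ with commuting module structures $\pi^\pm$ for the conformal nets $\mathcal A_\pm$, and a von Neumann algebra $\mathcal B(O)$ on $\mathcal H_{\rm cl}$ for each double cone $O$ of the cylinder. Put $U_{\rm cl}(g,h)=U^+(g)U^-(h)$. We require the following.

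- (Isotony and locality) $\mathcal B$ preserves inclusions, and the algebras of spacelike separated double cones commute.
- (Extension property) $\pi^+(\mathcal A_+(I))\vee\pi^-(\mathcal A_-(J))\subset\mathcal B(I\times J)$.
- (Conformal covariance) $\operatorname{Ad}U_{\rm cl}(g,h)$ maps $\mathcal B(I\times J)$ onto $\mathcal B(gI\times hJ)$.

If $\mathcal A_+=\mathcal A_-=\mathcal A$, we say that $\mathcal B$ is a bulk CFT **over $\mathcal A$**. A **vacuum** of $\mathcal B$ is a unit vector fixed by Möb × Möb.

A diffeomorphism covariant net in two dimensions is a bulk CFT over its two Virasoro subnets; cf. [KL04].

For each $O$ there is a sequence of conformal transformations tending to the identity that map $O$ compactly into itself. Hence $\mathcal B(O)$ is generated by the $\mathcal B(O_1)$ with $O_1\Subset O$. We call this **inner continuity**. The same argument applies to any covariant net.

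**Definition 2.2.** $\mathcal B$ is **complete** if each $\mathcal B(O)$ is a factor, $\mathcal B$ is split, $\mathcal B(O)'=\mathcal B(O')$ for the spacelike complement $O'$ of $O$, and
$$(\mathcal B(O_1)\vee\mathcal B(O_2))'=\mathcal B(D_1)\vee\mathcal B(D_2)$$
whenever $O_1,O_2$ have spacelike separated closures and $D_1\cup D_2$ is the spacelike complement of their union.

Write $\mathcal B[a,b]=\mathcal B(O[a,b])$. If $\mathcal B$ is complete, then for $a_1<a<b<b_1$ we have
$$\mathcal B[a,b]'\cap\mathcal B[a_1,b_1]=\mathcal B[a_1,a]\vee\mathcal B[b,b_1].\tag{2.1}$$

### 2.4 Open sectors and open CFTs

Let $\mathcal B$ be a bulk CFT over $\mathcal A$.

**Definition 2.3.** An **open sector** of $\mathcal B$ is an $\mathcal A$-module $(\mathcal K,\pi)$ with a representation $\varpi_O$ of $\mathcal B(O)$ on $\mathcal K$ for each $O=I\times J\in\mathcal O_{\rm op}$, such that:

- (a) $\varpi_{O_2}$ extends $\varpi_{O_1}$ if $O_1\subset O_2$;
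- (b) $\varpi_O\circ\pi^+_I=\pi_I$ and $\varpi_O\circ\pi^-_J=\pi_J$;
- (c) $\varpi_O(\mathcal B(O))$ commutes with $\pi(\mathcal A(E_+))$ and $\pi(\mathcal A(E_-))$.

It is **irreducible** if the algebras $\varpi_O(\mathcal B(O))$ generate $\mathfrak L(\mathcal K)$.

The next lemma adapts an argument from [Gui26, Sec. 4.4].

**Lemma 2.4.** In any open sector, for all $g\in\mathscr G_c$ and $O\in\mathcal O_{\rm op}$,
$$\operatorname{Ad}U(g)\circ\varpi_O=\varpi_{gO}\circ\operatorname{Ad}U_{\rm cl}(g,g).\tag{2.2}$$
Consequently, for any one $O$, the algebra $\varpi_O(\mathcal B(O))$ and the algebras $\pi(\mathcal A(K))$ together generate the whole sector.

*Proof.* Choose $O_1=I_1\times J_1\in\mathcal O_{\rm op}$ with $O\Subset O_1$, and suppose first that $gO\Subset O_1$. Choose $g_1\in\mathscr G_c(I_1)$ agreeing with $g$ on $I$, and $g_2\in\mathscr G_c(J_1)$ agreeing with $g$ on $J$. Then $g=g_1g_2k$, where $k$ fixes $I\cup J$ pointwise. Thus $k\in\mathscr G_c(E_+)\mathscr G_c(E_-)$.

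By (c), $U(k)$ commutes with $\varpi_O(\mathcal B(O))$. By locality, $U_{\rm cl}(k,k)$ commutes with $\mathcal B(O)$, and $U_{\rm cl}(g_2,g_1)$ commutes with $\mathcal B(O_1)$. By (b), $U(g_1g_2)=\varpi_{O_1}(U_{\rm cl}(g_1,g_2))$. These facts give (2.2).

So for each $O$, (2.2) holds for all $g$ near $1$. Applying this to $gO$, we see that the validity of (2.2) for a fixed $O$ is a locally constant function of $g$. Since $\mathscr G_c$ is connected, (2.2) always holds.

The last assertion follows because the $\pi(\mathcal A(K))$ generate an algebra containing $U(\mathscr G_c)$, and $\mathscr G$ is transitive on $\mathcal O_{\rm op}$. ∎

When $\mathcal B$ is complete, each $\varpi_O$ is faithful, and we often omit it from the notation.

**Definition 2.5.** An **open CFT** of $\mathcal B$ is an open sector $\mathcal K$ with a factor $N(K)$ on $\mathcal K$ for each interval $K$, such that $N$ preserves inclusions, $\operatorname{Ad}U(g)N(K)=N(gK)$, and
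$$\varpi_O(\mathcal B(O))=N(\widehat E)\cap N(E_+)'\qquad(O\in\mathcal O_{\rm op}).\tag{2.3}$$
We call $N$ the **left boundary net**. The **right boundary net** $M$ is defined by
$$M(K')=N(K)'.\tag{2.4}$$
The open CFT is **split** if $N$ is split, or equivalently if $M$ is.

Eq. (2.4) is the boundary-boundary Haag duality of [Gui26, Sec. 4.3]. Eq. (2.3) is equivalent to the bulk-boundary Haag duality of [Gui26, Sec. 4.5]:
$$\varpi_O(\mathcal B(O))'=N(E_+)\vee M(E_-).$$

Put $N[b]=N((-b,b))$ and $M[b]=N[b]'$ for $0<b<\pi$. Then $\mathcal B[a,b]=M[a]\cap N[b]$.

**Lemma 2.6.** In an open CFT, $\pi(\mathcal A(K))\subset N(K)\cap M(K)$. Moreover,
$$N[b_1]=N[b]\vee\mathcal B[a,b_1],\qquad M[a_1]=\mathcal B[a_1,b]\vee M[a]\qquad(a_1<a<b<b_1).\tag{2.5}$$

*Proof.* By (2.3), $\varpi(\mathcal B(I\times J))$ lies in $N(K)$ if $I,J\subset K$, and lies in $M(K)$ if $I-2\pi,J\subset K$. The first assertion follows from (b) and the additivity of $\mathcal A$.

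Let $K_0\subset K$. Any $K_1\Subset K$ is moved into $K_0$ by an element of $\mathscr G_c(K)$. By covariance and inner continuity,
$$N(K)=N(K_0)\vee\pi(\mathcal A(K)),$$
and the same holds for $M$. The interval $(-b_1,b_1)$ is covered by $(-b,b)$, $(a,b_1)$ and $(-b_1,-a)$. This gives the first identity in (2.5), and the second is symmetric. ∎

**Remark 2.7.** For complete $\mathcal B$, the bulk-boundary Haag duality for several double cones follows as in [Gui26, Sec. 4.5] from the bulk Haag duality for several double cones. The latter follows by induction from (2.1). Indeed, by the split property the right-hand side of (2.1) is a tensor product, and further relative commutants can be computed inside its two factors.

## 3 Existence of the open CFT

Fix a bulk CFT $\mathcal B$ over $\mathcal A$.

### 3.1 The induced open sector

Since $\mathcal A$ is split, (T1) shows that $\pi^+$ and $\pi^-$ combine to a representation of $\mathcal A(K_1)\otimes\mathcal A(K_2)$ on $\mathcal H_{\rm cl}$, for any intervals $K_1,K_2$. For $O=I\times J\in\mathcal O_{\rm op}$, let
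$$\mathcal X(O)=\{\xi:\mathcal H_0\otimes\mathcal H_0\to\mathcal H_{\rm cl}\ \text{ bounded and intertwining }\mathcal A(I')\otimes\mathcal A(J')\}.$$
This space has the following properties.

- It contains a unitary, since $\mathcal A(I')\otimes\mathcal A(J')$ is a type III factor.
- For $\xi,\eta\in\mathcal X(O)$ we have $\xi^*\eta\in\mathcal A(I)\otimes\mathcal A(J)$, by Haag duality for $\mathcal A$.
- $\mathcal B(O)\mathcal X(O)\subset\mathcal X(O)$, by the locality of $\mathcal B$.

The intervals $I$ and $J$ have disjoint closures on the circle. Hence $x\otimes y\mapsto xy$ defines a representation $m_O$ of $\mathcal A(I)\otimes\mathcal A(J)$ on $\mathcal H_0$.

Let $\mathcal K_O$ be the Hilbert space obtained from the algebraic tensor product of $\mathcal X(O)$ and $\mathcal H_0$ with the form
$$\langle\xi\otimes v|\eta\otimes w\rangle=\langle v|m_O(\xi^*\eta)w\rangle .$$
Write $L(\xi,O)v$ for the class of $\xi\otimes v$. If $\xi$ is unitary, then
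$$L(\eta,O)=L(\xi,O)\,m_O(\xi^*\eta)\qquad(\eta\in\mathcal X(O)).\tag{3.1}$$
In particular the form is positive, and $L(\xi,O):\mathcal H_0\to\mathcal K_O$ is unitary.

If $O_1\subset O_2$, the inclusion $\mathcal X(O_1)\subset\mathcal X(O_2)$ induces an isometry $\mathcal K_{O_1}\to\mathcal K_{O_2}$. It is onto because $\mathcal X(O_1)$ contains a unitary. The double cones containing a given point are closed under finite intersections, so these unitaries define a local system on the open strip. The strip is simply connected. We may therefore identify all $\mathcal K_O$ with one space $\mathcal K_{\rm ind}$, in such a way that
$$L(\xi,O_1)=L(\xi,O_2)\qquad(O_1\subset O_2,\ \xi\in\mathcal X(O_1)).$$

**Theorem 3.1.** $\mathcal K_{\rm ind}$ is an open sector of $\mathcal B$, with
$$\varpi_O(b)L(\eta,O)=L(b\eta,O).$$
If $\mathcal B$ has a vacuum, so does $\mathcal K_{\rm ind}$.

*Proof.* By (3.1), for unitary $\xi$ the formula
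$$\varpi_O(b)=L(\xi,O)\,m_O(\xi^*b\xi)\,L(\xi,O)^*\tag{3.2}$$
defines a representation with the stated property. It satisfies (a).

Step 1. Fix an interval $K$. Say that $O=I\times J$ *avoids* $K$ if $I$ and $J$ are disjoint from $K+2\pi\mathbb Z$. In that case $\mathcal A(K)$ commutes with the image of $m_O$. By (3.1), there is a unique representation $\pi_K^O$ of $\mathcal A(K)$ with
$$\pi^O_K(x)L(\eta,O)=L(\eta,O)x\qquad(\eta\in\mathcal X(O)).$$
It is unchanged when $O$ is replaced by a smaller double cone. We claim that it does not depend on $O$ at all.

Put $C_n=K'+2\pi n$. A double cone avoiding $K$ lies in the intersection $T_{m,n}$ of the strip with some $C_m\times C_n$, where $m=n$ or $m=n+1$. Each $T_{m,n}$ is convex, so $\pi^O_K$ is the same for all $O\subset T_{m,n}$.

To compare $T_{n,n}$ with $T_{n+1,n}$, choose $O_1=I_1\times J$ in the first and $O_2=I_2\times J$ in the second, with the same $J$. Let $I$ be the convex hull of $I_1\cup I_2$. Then $O=I\times J$ belongs to $\mathcal O_{\rm op}$, and $I$ contains a translate of $K$. For $x\in\mathcal A(K)$ and $\eta\in\mathcal X(O_i)$, we have $\pi^+(x)\eta=\eta(x\otimes1)$. Hence
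$$\varpi_O(\pi^+(x))L(\eta,O)=L(\eta(x\otimes1),O)=L(\eta,O)x.\tag{3.3}$$
Thus $\pi^{O_1}_K(x)=\varpi_O(\pi^+(x))=\pi^{O_2}_K(x)$. The same argument, with $I$ fixed and $\pi^-$ in place of $\pi^+$, compares $T_{n+1,n}$ with $T_{n+1,n+1}$. This proves the claim, and we write $\pi_K$ for $\pi_K^O$.

Step 2. A double cone avoiding $K$ also avoids $K+2\pi$ and every subinterval of $K$. So $\pi$ is an $\mathcal A$-module structure.

To prove (b), let $I\times J\in\mathcal O_{\rm op}$. Enlarge $I$ slightly, and choose an interval $I_1$ in the added part. Then $I_1\times J$ avoids $I$, and the computation (3.3) with $K=I$ gives $\varpi\circ\pi_I^+=\pi_I$. The statement for $J$ is proved in the same way.

Since $O$ avoids $E_\pm$, (c) follows from (3.2).

Step 3. A vacuum of $\mathcal B$ gives an isometric map of $\mathcal A\otimes\mathcal A$-modules $\iota:\mathcal H_0\otimes\mathcal H_0\to\mathcal H_{\rm cl}$. It belongs to every $\mathcal X(O)$, so $L(\iota,O)$ is an isometry that does not depend on $O$. By Step 1, it is a map of $\mathcal A$-modules $\mathcal H_0\to\mathcal K_{\rm ind}$. ∎

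### 3.2 Irreducible open sectors

**Proposition 3.2.** Assume that $\mathcal B$ is split. Let $\mathcal K$ be an open sector, and let $Z$ be a maximal abelian subalgebra of its commutant. Then in the decomposition $\mathcal K=\int^\oplus\mathcal K_z$ over $Z$, almost every $\mathcal K_z$ is an irreducible open sector. If $\mathcal K$ has a vacuum, then so do the $\mathcal K_z$ for a set of positive measure.

*Proof.* A representation of a type I factor commuting with $Z$ acts on the first factor of a tensor product, with $Z$ acting on the second. It is therefore a direct integral of normal representations.

Each $\mathcal B(O)$ and each $\mathcal A(K)$ lies in a type I factor inside a slightly larger algebra of the same kind. Hence $\varpi_O$ and $\pi_K$ are direct integrals of normal representations $\varpi_{O,z}$ and $\pi_{K,z}$.

Consider only those $O$ and $K$ whose endpoints lie in $\pi\mathbb Q$. The module axioms and (a)–(c) then form a countable list of identities and commutation relations between normal representations. For almost every $z$ they hold on countable weakly dense subalgebras. By normality, they hold on the whole algebras.

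For arbitrary $O$ and $K$, define $\varpi_{O,z}$ and $\pi_{K,z}$ by restriction from larger rational ones. This is consistent, because the intersection of two such rational sets is again rational. The module axioms and (a), (b) are inherited. Condition (c) holds for every interval compactly contained in $E_\pm$, hence for $E_\pm$ by additivity.

Since $Z$ is maximal abelian in the commutant, almost every $\mathcal K_z$ is irreducible [Tak79, Sec. IV.8].

Finally, each $U(g)$ is a product of local operators, so $U(g)=\int^\oplus U_z(g)$. Let $\Omega=\int^\oplus\Omega_z$ be a vacuum. Almost every $\Omega_z$ is fixed by a countable dense subgroup of Möb, hence by Möb. ∎

### 3.3 Haag duality

For an open sector $\mathcal K$, define
$$N(K)=\bigvee_{I,\,J\subset K}\varpi(\mathcal B(I\times J)),\qquad N^r(K)=\bigvee_{I-2\pi,\,J\subset K}\varpi(\mathcal B(I\times J)),\tag{3.4}$$
where $I\times J$ ranges over $\mathcal O_{\rm op}$. These nets preserve inclusions, and they are covariant by Lem. 2.4. Both contain $\pi(\mathcal A(K))$, by (b) and additivity.

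Moreover, $N(K)$ commutes with $N^r(K')$. Indeed, a double cone appearing in $N(K)$ and one appearing in $N^r(K')$ are spacelike separated, and they lie in a common element of $\mathcal O_{\rm op}$.

**Theorem 3.3.** Assume that $\mathcal B$ is complete. Then every irreducible open sector, with the net $N$ of (3.4), is an open CFT.

*Proof.* Write $N^r[b]=N^r((b-2\pi,-b))$. Fix $0<a<b<\pi$. We first show that
$$\mathcal B[a,b]'=N[a]\vee N^r[b].\tag{3.5}$$
The inclusion $\supset$ is clear.

Choose $0<a_2<a_1<a$ and $b<b_1<b_2<\pi$, and a type I factor $F$ with
$$\mathcal B[a,b]\subset F\subset\mathcal B[a_1,b_1].$$
Put
$$R=N[a_1]\vee N^r[b_1]\vee\big(F'\cap\mathcal B[a_2,b_2]\big).$$
Then $R$ commutes with $F$. By (T1), $F\vee R$ contains $\mathcal B[a_2,b_2]$. It therefore contains $\pi(\mathcal A(K))$ for the four intervals
$$(-a_1,a_1),\qquad(a_2,b_2),\qquad(-b_2,-a_2),\qquad(b_1-2\pi,-b_1).$$
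These cover the circle, so by additivity $F\vee R$ contains every $\pi(\mathcal A(K))$. By Lem. 2.4 and irreducibility, $F\vee R=\mathfrak L(\mathcal K)$. Hence $R=F'$, by (T1).

Since $\mathcal B[a,b]'$ contains the type I factor $F'$, we obtain
$$\begin{aligned}\mathcal B[a,b]'&=(\mathcal B[a,b]'\cap F)\vee R\\&\subset\big(\mathcal B[a,b]'\cap\mathcal B[a_2,b_2]\big)\vee N[a_1]\vee N^r[b_1].\end{aligned}$$
By (2.1), the term in parentheses is $\mathcal B[a_2,a]\vee\mathcal B[b,b_2]$, which lies in $N[a]\vee N^r[b]$. This proves (3.5).

The algebra in (3.5) is a factor, and $N[a]$ commutes with $N^r[b]$. So $N[a]$ is a factor. Moreover,
$$\mathcal B[a,b]\subset N[b]\cap N[a]'\subset N^r[b]'\cap N[a]'=\mathcal B[a,b].$$
This is (2.3) for $O[a,b]$. The general case follows by covariance. ∎

**Theorem 3.4.** Every complete bulk CFT over a conformal net $\mathcal A$ has an open CFT.

*Proof.* Combine Thm. 3.1, Prop. 3.2 and Thm. 3.3. ∎

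### 3.4 The vacuum and PCT symmetry

Let $\mathfrak J$ be the modular conjugation of $\mathcal A((0,\pi))$ with respect to the vacuum, and let $\mathfrak r(u)=-u$.

**Theorem 3.5.** Let $\mathcal B$ be complete, and let $\mathcal K$ be an irreducible open sector with a vacuum $\Omega$. Such a sector exists whenever $\mathcal B$ has a vacuum. Then the open CFT of Thm. 3.3 has the following properties.

1. $\Omega$ is cyclic and separating for all $N(K)$ and $M(K)$, and it is the only vacuum up to a phase.
2. There is an antiunitary involution $\Theta$ on $\mathcal K$ with
$$\Theta N(K)\Theta=M(\mathfrak rK),\qquad\Theta\pi_K(x)\Theta=\pi_{\mathfrak rK}(\mathfrak Jx\mathfrak J),\qquad\Theta U(g)\Theta=U(\mathfrak rg\mathfrak r).$$

*Proof.* Existence follows from Thm. 3.1 and Prop. 3.2.

(1) The time translates of any bulk algebra generate all $\pi(\mathcal A(K))$. By Lem. 2.4, they generate $\mathfrak L(\mathcal K)$. Since $L_0\geq0$, the Reeh–Schlieder argument shows that $\Omega$ is cyclic for every $\mathcal B(O)$. It is thus cyclic for all $N(K)$ and $M(K)$, and separating by (2.4).

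Put $K_+=(0,\pi)$. Let $T_0$ and $T_\pi$ be the parabolic one-parameter subgroups of Möb fixing $0$ and $\pi$, parametrized so that they map $K_+$ into itself for $s\geq0$. Let $p$ be the projection onto the Möb-invariant vectors, which are the $T_0$-invariant vectors.

For $x\in N(K_+)$, let $y\in N(K_+)$ be a weak limit point of
$$\frac1t\int_0^t\operatorname{Ad}U(T_0(s))x\,ds\qquad(t\to\infty).$$
By the mean ergodic theorem, $y\Omega=px\Omega$. For $g\in$ Möb near $1$, the operators $y$ and $\operatorname{Ad}U(g)y$ lie in a common $N(K)$ and agree on $\Omega$, so they are equal. Hence $y$ is Möb-invariant and lies in every $N(K)$. It then commutes with every $M(K)$, hence with every bulk algebra, so it is a scalar. Thus $p$ has rank one.

(2) Let $S$ be the Tomita operator of $(N(K_+),\Omega)$, and let $\Theta$ be its modular conjugation. We use Borchers' theorem [Bor00]. It says that if a one-parameter unitary group $V(s)$ fixes $\Omega$, has a generator of definite sign, and conjugates the algebra into itself for $s\geq0$, then $\Theta V(s)\Theta=V(-s)$.

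This applies to $T_0$ and $T_\pi$, which generate Möb. So $\Theta U(g)\Theta=U(\mathfrak rg\mathfrak r)$ for $g\in$ Möb. Also $\Theta N(K_+)\Theta=N(K_+)'=M(\mathfrak rK_+)$. Since Möb is transitive on intervals, the first identity follows.

Identify the submodule generated by $\Omega$ with $\mathcal H_0$, and let $S_0$ be the Tomita operator of $\mathcal A(K_+)$ on it. By Lem. 2.6 and Haag duality for $\mathcal A$, we have $S\supset S_0$ and $S^*\supset S_0^*$. So $\mathcal H_0$ reduces $S$, and $\Theta$ restricts to $\mathfrak J$ on $\mathcal H_0$.

The two sides of the second identity therefore agree on $\Omega$. Both lie in $M(\mathfrak rK)$, so they are equal. The third identity follows from the second by [Gui26, Sec. 2.7]. ∎

In this situation the factors $N(K)$ and $M(K)$ are of type III$_1$, by the usual argument for half-sided translations with a unique invariant vector [Bor00]. Thus $(\mathcal K,N,M)$ has all the properties that [Gui26, Sec. 4.2] lists for a state space $\mathcal H_{{\rm op}(i,i)}$ and its two boundary nets.

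### 3.5 Topological interfaces

Let $\mathcal B_1,\mathcal B_2$ be bulk CFTs over $(\mathcal A_+,\mathcal A_-)$. Their **folded product** is
$$\mathcal B(I\times J)=\mathcal B_1(I\times J)\otimes\mathcal B_2(J\times I).$$
It is a bulk CFT over $\mathcal A=\mathcal A_+\otimes\mathcal A_-$, with
$$\pi^+(x\otimes y)=\pi_1^+(x)\otimes\pi_2^-(y),\qquad\pi^-(x\otimes y)=\pi_1^-(y)\otimes\pi_2^+(x).$$
An open CFT of $\mathcal B$ is, after unfolding, an interface across which $\mathcal A_+$ and $\mathcal A_-$ are both continuous. We call it a **topological interface**.

**Corollary 3.6.** Any two complete bulk CFTs over $(\mathcal A_+,\mathcal A_-)$ are joined by a topological interface. In particular, this holds for any two complete CFTs with the same central charges.

*Proof.* The folded product is complete, by the commutation theorem for tensor products. Apply Thm. 3.4. For the last statement take $\mathcal A_\pm=\mathrm{Vir}_{c_\pm}$. ∎

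For a common rational chiral algebra, this corresponds to the result of [FFRS10] on generalized orbifolds.

## 4 Morita equivalence of boundary nets

In this chapter all bulk CFTs are complete and are over a fixed conformal net $\mathcal A$.

### 4.1 Morita equivalence determines the bulk

**Definition 4.1.** Let $X$ be the left or right boundary net of an open CFT on $(\mathcal K_1,\pi_1,U_1)$. An **action** of $X$ on an $\mathcal A$-module $(\mathcal K,\pi,U)$ is a family of representations $\rho_K$ of the $X(K)$, compatible with inclusions, such that
$$\rho_K\circ\pi_{1,K}=\pi_K,\qquad\operatorname{Ad}U(g)\circ\rho_K=\rho_{gK}\circ\operatorname{Ad}U_1(g).$$
Two open CFTs $(\mathcal K_1,N_1,M_1)$ and $(\mathcal K_2,N_2,M_2)$ are **Morita equivalent** if $N_1$ and $M_2$ act on a common $\mathcal A$-module, in such a way that $N_1(K)$ and $M_2(K')$ are commutants of each other for all $K$.

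This is the notion of [Gui26, Sec. 1.2]. Morita equivalence preserves the split property, since $N_1$ is split on the common module exactly when $M_2$ is.

Two bulk CFTs are **isomorphic** if there are isomorphisms $\mathcal B_1(O)\to\mathcal B_2(O)$, for $O\in\mathcal O_{\rm op}$, compatible with inclusions and with $\pi^\pm$.

**Proposition 4.2.** A Morita equivalence of open CFTs induces an isomorphism of their bulk CFTs.

*Proof.* By (2.3) and (2.4),
$$\mathcal B_1(O)\simeq N_1(\widehat E)\cap N_1(E_+)',\qquad\mathcal B_2(O)\simeq M_2(E_+')\cap M_2(E_-)'.$$
On the common module, both are represented faithfully onto $N_1(\widehat E)\cap M_2(E_+')$. The resulting isomorphisms respect inclusions and $\pi^\pm$. ∎

If $\mathcal B_1=\mathcal B_2=\mathcal B$ and this isomorphism is the identity, we speak of Morita equivalence **over $\mathcal B$**. The common module is then an open CFT of $\mathcal B$, with boundary nets $N_1$ and $M_2$.

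### 4.2 The boundary factor $P$

Fix points $0<a_1<b_1<a_2<b_2<a_3<b_3<\pi$.

**Definition 4.3.** $\mathcal B$ is **factorizable** if there are commuting type I factors $G_1,G_2$ with
$$G_1\subset\mathcal B[a_1,b_2],\qquad G_2\subset\mathcal B[a_2,b_3],\qquad\mathcal B[b_1,a_3]\subset G_1\vee G_2 .$$

*Explanation.* By covariance, the condition does not depend on the six points. By Haag duality, the third inclusion says that the type I factor $G_3=(G_1\vee G_2)'$ is localized in the arc $a_3<x<b_1+2\pi$. Thus $\mathfrak L(\mathcal H_{\rm cl})=G_1\otimes G_2\otimes G_3$ is a factorization over three arcs that overlap only near the three cuts.

If $\mathcal B$ has a split open CFT, then it is factorizable. Indeed, choose type I factors $F_k$ with $N[a_k]\subset F_k\subset N[b_k]$, and put
$$G_1=F_1'\cap F_2,\qquad G_2=F_2'\cap F_3 .$$
The three inclusions follow from $\mathcal B[a,b]=M[a]\cap N[b]$ and $G_1\vee G_2=F_1'\cap F_3$.

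In Sec. 4.2–4.4 we assume that $\mathcal B$ is factorizable, and we fix $G_1$ and $G_2$. For an open CFT of $\mathcal B$, define
$$P=N[a_2]\vee G_1\subset N[b_2],\qquad Q=G_2\vee M[b_2]\subset M[a_2].$$
We call $P$ the **boundary factor**. Put $S=G_2\cap\mathcal B[a_2,b_2]$. This algebra depends only on the bulk.

**Lemma 4.4.** $P$ is a properly infinite factor with commutant $Q$. Moreover,
$$N[a_3]\subset P\vee G_2,\qquad M[b_1]\subset G_1\vee Q,\tag{4.1}$$
$$N[b_2]=P\vee S,\qquad M[b_2]=Q\cap S'.\tag{4.2}$$

*Proof.* The algebra $N[a_2]$ commutes with $Q$, and $G_1$ commutes with $G_2$ and $M[b_2]$. So $P$ commutes with $Q$. Eq. (4.1) follows from (2.5) and $\mathcal B[b_1,a_3]\subset G_1\vee G_2$.

By (4.1) and (T1),
$$P'=M[a_2]\cap G_1'\subset(G_1\vee Q)\cap G_1'=Q.$$
Hence $P'=Q$. By (4.1) again, $P\vee Q$ contains $N[b_2]\vee M[b_2]=\mathfrak L(\mathcal K)$, so $P$ is a factor. Both $P$ and $Q$ are properly infinite, because each contains a type III factor $\pi(\mathcal A(K))$.

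We have $P\subset N[b_2]\subset P\vee G_2\simeq P\otimes G_2$. By (T2),
$$N[b_2]=P\vee(G_2\cap N[b_2]).$$
Since $G_2\subset M[a_2]$, the intersection equals $S$. Taking commutants completes the proof of (4.2). ∎

### 4.3 Gluing two half-strips

We need two lemmas that turn local data into modules and actions.

**Lemma 4.5.** Let $K_L,K_R$ be intervals covering the circle, and let $\pi^L,\pi^R$ be representations of $\mathcal A(K_L),\mathcal A(K_R)$ on $\mathcal K$. Assume that they agree on every interval contained in both. Assume also that $\pi^L(\mathcal A(K_1))$ commutes with $\pi^R(\mathcal A(K_2))$ whenever $K_1\subset K_L$ and $K_2\subset K_R$ are disjoint on the circle. Then $\pi^L$ and $\pi^R$ extend to a unique $\mathcal A$-module structure on $\mathcal K$.

*Proof.* Regard all intervals as subsets of the circle. By additivity, each $\mathcal A(K)$ has at most one representation agreeing with $\pi^L$ and $\pi^R$ on the subintervals of $K$ where these are defined. Such representations are automatically compatible with inclusions. So it suffices to construct one for each $K$.

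By symmetry, assume that $K'$ meets $K_L$. The complement of $K_R$ is a compact subinterval of $K_L$. Hence there are an interval $K_1\Subset K_L$ and $g\in\mathscr G_c(K_1)$ with $gK\subset K_R$. Put $w=\pi^L(U_0(g))$ and
$$\pi_K(x)=w^*\,\pi^R\big(U_0(g)xU_0(g)^*\big)\,w .$$

If $K_0\subset K\cap K_L$, then $gK_0\subset K_L\cap K_R$, so $\pi_K=\pi^L$ on $\mathcal A(K_0)$. If $K_0\subset K$ is disjoint from $K_1$, then $K_0=gK_0\subset K_R$ and $w$ commutes with $\pi^R(\mathcal A(K_0))$. So $\pi_K=\pi^R$ on $\mathcal A(K_0)$.

Intervals of these two kinds cover $K$. By additivity, $\pi_K$ has the required property. ∎

**Lemma 4.6.** Let $X$ be as in Def. 4.1, let $K_0\Subset K_1$, and let $(\mathcal K,\pi,U)$ be an $\mathcal A$-module. Let $\rho$ be a representation of $X(K_1)$ on $\mathcal K$ such that $\rho\circ\pi_{1,K_1}=\pi_{K_1}$, and such that $\rho(X(K_0))$ commutes with $\pi(\mathcal A(K_0'))$. Then there is an action of $X$ on $\mathcal K$ with $\rho_K=\rho|_{X(K)}$ for all $K\Subset K_1$.

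*Proof.* For any interval $K$, choose $g\in\mathscr G_c$ with $gK=K_0$, and put
$$\rho_K=\operatorname{Ad}U(g)^*\circ\rho\circ\operatorname{Ad}U_1(g).$$
Two choices of $g$ differ by an element preserving $K_0$. Write this element as $k_1k_2$, with $k_1\in\mathscr G_c(K_1)$ and $k_2\in\mathscr G_c(K_0')$. Then $U(k_1)=\rho(U_1(k_1))$. Also $U_1(k_2)$ commutes with $X(K_0)$, and $U(k_2)$ commutes with $\rho(X(K_0))$. So $\rho_K$ does not depend on $g$, and covariance follows.

If $K\Subset K_1$, we may take $g\in\mathscr G_c(K_1)$, which gives $\rho_K=\rho|_{X(K)}$. Compatibility with inclusions and with $\pi$ reduces to this case by covariance. ∎

**Proposition 4.7.** Let $(\mathcal K_i,N_i,M_i)$, $i=1,2$, be open CFTs of $\mathcal B$. Let $\mathcal K$ be a Hilbert space with commuting representations of $P_1$ and $Q_2$.

Then $\mathcal K$ is, in a unique way, an $\mathcal A$-module with actions of $N_1$ and $M_2$ that extend these representations and restrict to the same action of $\mathcal B$. With this action $\mathcal K$ is an open sector. If $P_1'=Q_2$ on $\mathcal K$, then $N_1(K)'=M_2(K')$ for all $K$.

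*Proof.* Step 1. The algebra $G_1\subset P_1$ and the algebra $G_2\subset Q_2$ both act on $\mathcal K$. By (T1), we obtain representations of $P_1\vee G_2$ and of $G_1\vee Q_2$, which agree on $G_1\vee G_2$. By (4.1), they restrict to a representation $\rho^L$ of $N_1[a_3]$ and a representation $\rho^R$ of $M_2[b_1]$. These agree on $\mathcal B[b_1,a_3]$.

By (4.2), $\rho^L(N_1[b_2])=P_1\vee S$ and $\rho^R(M_2[b_2])=Q_2\cap S'$. So these two algebras commute. If $P_1'=Q_2$, they are commutants of each other.

Step 2. Put $K_L=(-a_3,a_3)$ and $K_R=(b_1-2\pi,-b_1)$. Restricting $\rho^L$ and $\rho^R$ gives representations $\pi^L$ of $\mathcal A(K_L)$ and $\pi^R$ of $\mathcal A(K_R)$. On the circle, the overlap of $K_L$ and $K_R$ consists of $(b_1,a_3)$ and $(-a_3,-b_1)$. There $\pi^L=\pi^R$, by Step 1 and (b).

We check the commutation hypothesis of Lem. 4.5. The interval $K_L$ is covered by the overlap and $(-a_2,a_2)$. The interval $K_R$ is covered by the overlap and $(b_2-2\pi,-b_2)$. By additivity, we may assume that each of the two disjoint intervals lies in one member of the corresponding cover.

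If either lies in the overlap, then both lie in the domain of a single representation, and the locality of $\mathcal A$ applies. Otherwise their algebras act through $P_1$ and $Q_2$ respectively, and hence commute. So Lem. 4.5 makes $\mathcal K$ an $\mathcal A$-module.

Step 3. Apply Lem. 4.6 to $\rho^L$ with $K_0=(-b_2,b_2)$, and to $\rho^R$ with $K_0=(b_2-2\pi,-b_2)$. Its commutation hypothesis holds by Step 1 and Lem. 2.6. We obtain actions of $N_1$ and $M_2$ extending the given representations of $P_1$ and $Q_2$.

The two resulting actions of $\mathcal B$ agree on $\mathcal B[a_2,b_2]$, hence on every $\mathcal B(O)$ by covariance. Conditions (a) and (b) of Def. 2.3 are inherited from $\mathcal K_1$. Condition (c) is a relation inside $N_1(\widehat E)$ for $E_+$, and inside $M_2(E_+')$ for $E_-$. The last assertion of the proposition follows from Step 1 by covariance.

Finally, any structure with the stated properties restricts to $\rho^L$ and $\rho^R$. These determine $\pi$, hence $U$, hence both actions. ∎

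### 4.4 The classification

**Theorem 4.8.** Let $\mathcal B$ be factorizable.

1. Two open CFTs of $\mathcal B$ are Morita equivalent over $\mathcal B$ if and only if their boundary factors are isomorphic.
2. An open CFT of $\mathcal B$ is split if and only if its boundary factor is of type I.

*Proof.* (1) Given an isomorphism $P_1\to P_2$, let $P_1$ act on $\mathcal K_2$ through it. Then $P_1'=Q_2$, and Prop. 4.7 gives a Morita equivalence over $\mathcal B$.

Conversely, let $\mathcal K$ be a Morita equivalence over $\mathcal B$. By Lem. 4.4, the commutant of $Q_2$ is $P_1$ on $\mathcal K$, and it is $P_2$ on $\mathcal K_2$. Two representations of a factor on separable Hilbert spaces with properly infinite commutants are unitarily equivalent. So $P_1\simeq P_2$.

(2) We have $N[a_2]\subset P\subset N[b_2]$. If $P$ is of type I, then $N$ is split by covariance.

Conversely, let $F$ be a type I factor with $N[b_2]\subset F\subset N[a_3]$. By (4.1), $P\subset F\subset P\otimes G_2$. By (T2), $P$ is a tensor factor of $F$, so it is of type I. ∎

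**Corollary 4.9.** Two split open CFTs are Morita equivalent if and only if their bulk CFTs are isomorphic. For split open CFTs of the same $\mathcal B$, the open CFT with left boundary net $N_1$ and right boundary net $M_2$ is unique up to unitary equivalence.

*Proof.* One direction is Prop. 4.2. For the other, use the isomorphism to regard both as open CFTs of one bulk CFT. This bulk CFT is factorizable by Sec. 4.2. Both boundary factors are of type I$_\infty$, so Thm. 4.8 applies.

For uniqueness, note that $P_1\otimes Q_2$ is a type I factor, and so has only one irreducible representation. Now apply the uniqueness in Prop. 4.7. ∎

Cor. 4.9 supplies the state spaces $\mathcal H_{{\rm op}(i,j)}$ of [Gui26, Sec. 1.2] for all pairs of split left and right boundary conditions. It also shows that Gui's list of split boundary conditions is exhaustive in the Cardy case.

**Corollary 4.10.** Let $\mathcal B_{\rm cl}$ be the Cardy-type bulk CFT of $\mathcal A$ constructed in [Gui26]. Every split left boundary net of $\mathcal B_{\rm cl}$ is isomorphic to $K\mapsto\operatorname{End}_{\mathcal A(K')}(\mathcal H_i)$ for some $\mathcal A$-module $\mathcal H_i$.

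*Proof.* By [Gui26, Sec. 4.5], $\mathcal H_0$ with $N=M=\mathcal A$ is an open CFT of $\mathcal B_{\rm cl}$. It is split. So $\mathcal B_{\rm cl}$ is split, by the construction of $G_1$ in Sec. 4.2. The remaining conditions of completeness are proved in [Gui26, Sec. 3.3 and 3.11].

By Cor. 4.9, any split left boundary net acts on some $\mathcal A$-module $\mathcal H_i$ in Haag duality with $\mathcal A$. ∎

### 4.5 Existence of split boundary nets

**Theorem 4.11.** A complete bulk CFT over $\mathcal A$ has a split open CFT if and only if it is factorizable.

*Proof.* Necessity was shown in Sec. 4.2. For sufficiency, let $(\mathcal K,N)$ be an open CFT as in Thm. 3.3, so that $N$ is generated by bulk algebras.

Let $P$ act on the first factor of $\mathcal K\otimes\mathcal K$, and let $Q$ act on the second. Prop. 4.7 makes $\mathcal K\otimes\mathcal K$ an open sector. Let $\mathcal M$ be the algebra generated by this sector. It contains $P\otimes1$, because $P$ is generated by subalgebras of bulk algebras. It lies in $P\otimes Q$, by Lem. 2.4 and Steps 1 and 2 of the proof of Prop. 4.7. By (T2), $\mathcal M=P\otimes Q_0$ for some $Q_0\subset Q$.

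Choose maximal abelian subalgebras $Z_1\subset P'$ and $Z_2\subset Q_0'$. Then $Z_1\otimes Z_2$ is maximal abelian in $\mathcal M'$. By Prop. 3.2 and Thm. 3.3, almost every fiber $\mathcal K^1_z\otimes\mathcal K^2_w$ is an open CFT, with left boundary net $N_{z,w}$ given by (3.4).

By inner continuity, $P$ is generated by $G_1$ and the algebras $\mathcal B(I\times J)$ with rational $I,J\subset(-a_2,a_2)$. In almost every fiber, these algebras act on the first tensor factor. They generate $\mathfrak L(\mathcal K^1_z)$ there, since $Z_1$ is maximal abelian in $P'$. Therefore
$$N_{z,w}[a_2]\subset\mathfrak L(\mathcal K^1_z)\otimes1=N_{z,w}[a_2]\vee G_1\subset N_{z,w}[b_2].$$
By covariance, $N_{z,w}$ is split. ∎

### 4.6 Morita inequivalent boundary nets with the same bulk

Let $\mathcal V$ be the conformal net of the $E_8$ lattice $\Lambda\subset\mathbb R^8$. It is split and satisfies Haag duality for two intervals [DX06]. Hence
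$$\mathcal B(I\times J)=\mathcal V(I)\otimes\mathcal V(J)$$
is a complete bulk CFT over $\mathrm{Vir}_8$.

**Theorem 4.12.** This bulk CFT has two open CFTs that are not Morita equivalent. Each has a unique vacuum and a PCT operator as in Thm. 3.5.

*Proof.* The first open CFT is the vacuum space of $\mathcal V$, with $\varpi(x\otimes y)=xy$ and $N=M=\mathcal V$. It is split. It suffices to construct a second one that is not split.

Step 1. Let $\mathcal U\subset\mathcal V$ be the Heisenberg subnet, generated by Weyl operators $W(h)$ with $h\in C^\infty(\mathbb R/2\pi\mathbb Z,\mathbb R^8)$. It contains the Virasoro subnet of $\mathcal V$. For a smooth periodic function $F$ with values in $\mathbb R^8$, let $\alpha_F$ be the automorphism
$$W(h)\mapsto e^{i\int\langle F,h\rangle}W(h).$$
We say that a unitary $\psi$ *induces* $\alpha_F$ if $\psi^*W(h)\psi=\alpha_F(W(h))$ for all $h$. We use the following facts [BMT88, DX06].

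- Twisting the vacuum module by $\alpha_F$ gives the irreducible module $\mathcal H_p$ of charge $p=\int F$. Different charges give inequivalent modules.
- If $\int F=0$, then $\alpha_F$ is induced by a Weyl operator $W(k)$, where $k$ is a fixed multiple of a primitive of $F$. If $F$ is supported in an interval, $k$ can be chosen supported in the same interval.
- The vacuum space of $\mathcal V$ is $\bigoplus_{\lambda\in\Lambda}\mathcal H_\lambda$. For $\lambda\in\Lambda$ and $f$ supported in $I$ with $\int f=1$, there is a unitary in $\mathcal V(I)$ inducing $\alpha_{\lambda f}$.

Choose $r\in O(8)$ with $\Lambda\cap r\Lambda=0$. Almost every $r$ has this property. Regard $\mathcal B$ as a bulk CFT over $\mathcal U$, with
$$\pi^+(W(h))=W(h)\otimes1,\qquad\pi^-(W(h))=1\otimes W(r^{-1}h).$$
The two Virasoro actions are unchanged, since $r$ preserves the stress tensor. For $\gamma=(\lambda,\mu)\in\Lambda\oplus\Lambda$, put $q(\gamma)=\lambda+r\mu$. The map $q$ is injective. Its image has rank $16$, so it is not discrete in $\mathbb R^8$.

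Step 2. Consider the induced sector $\mathcal K=\mathcal K_{\rm ind}$ over $\mathcal U$, with the vacuum $\Omega$ coming from $\iota$ as in Thm. 3.1. Fix $O=I\times J\in\mathcal O_{\rm op}$, and functions $f,f'$ of integral $1$ with compact supports in $I,J$. For each $\gamma$, let $b_\gamma\in\mathcal B(O)$ be the tensor product of unitaries inducing $\alpha_{\lambda f}$ and $\alpha_{\mu f'}$.

Apply (b) to $O$, and apply (c) to a smaller double cone containing the supports. By additivity, $\varpi(b_\gamma)$ induces $\alpha_{\lambda f+r\mu f'}$.

The isometries $b_\gamma\iota\in\mathcal X(O)$ have mutually orthogonal ranges spanning $\mathcal H_{\rm cl}$. By (3.1) and the normality of $m_O$, the isometries $L(b_\gamma\iota,O)=\varpi(b_\gamma)L(\iota,O)$ have mutually orthogonal ranges spanning $\mathcal K$. Thus
$$\mathcal K=\bigoplus_\gamma\mathcal K_\gamma,\qquad\mathcal K_\gamma\simeq\mathcal H_{q(\gamma)} .$$

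The summands are inequivalent irreducible $\mathcal U$-modules. Therefore any unitary inducing $\alpha_F$ with $\int F=q(\gamma)$ maps $\mathcal K_{\gamma'}$ onto $\mathcal K_{\gamma+\gamma'}$. In particular, the $\varpi(b_\gamma)$ permute the summands transitively, so $\mathcal K$ is irreducible. By Thm. 3.3 and 3.5, it is an open CFT with a unique vacuum and a PCT operator. It remains one over the subnet $\mathrm{Vir}_8\subset\mathcal U$.

Step 3. Fix $0<a<b<\pi$, and functions $f_1,f_2$ of integral $1$ supported in $(-a,a)$ and $(b-2\pi,-b)$ respectively. Apply Step 2 to a double cone whose algebra lies in $N[a]$, and multiply $\varpi(b_\gamma)$ by a suitable Weyl operator in $N[a]$. This gives a unitary $\psi_\gamma\in N[a]$ inducing $\alpha_{q(\gamma)f_1}$. In the same way we get a unitary $\chi_\gamma\in M[b]$ inducing $\alpha_{q(\gamma)f_2}$.

The unitary $\chi_\gamma^*\psi_\gamma$ induces $\alpha_{q(\gamma)(f_1-f_2)}$. On the irreducible summand $\mathcal K_0$ it is therefore a phase times $W(q(\gamma)k)$, where the real function $k$ does not depend on $\gamma$. Choose distinct $\gamma_n$ with $q(\gamma_n)\to0$. Then
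$$|\langle\Omega|\chi_{\gamma_n}^*\psi_{\gamma_n}\Omega\rangle|\to1.\tag{4.3}$$

Suppose that $N$ is split. By (T1), $x\otimes y\mapsto\langle\Omega|yx\Omega\rangle$ extends to a normal state on $N[a]\otimes M[b]$. The unitaries $\psi_{\gamma_n}\otimes\chi_{\gamma_n}^*$ tend weakly to $0$ on $\mathcal K\otimes\mathcal K$, since they shift the grading of the first factor by the distinct elements $\gamma_n$. This contradicts (4.3). So $N$ is not split. ∎

**Remark 4.13.** The bulk CFT above is factorizable. By Thm. 4.11, it has a split open CFT over $\mathcal U$, even for the irrational gluing $r$.

However, $e^{-\beta L_0}$ is not of trace class on any of its open sectors over $\mathcal U$. If it were, the sector would contain some $\mathcal H_p$. Applying the unitaries $\varpi(b_\gamma)$, it would then contain every $\mathcal H_{p+q(\gamma)}$, and infinitely many of these have bounded lowest weight. So Thm. 3.4 and Thm. 4.11 cannot, for general $\mathcal A$, be strengthened to give finite boundary entropy.
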